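\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[hidelinks]{hyperref}

\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\frk}{frk}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\length}{len}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Fdiv}{Fdiv}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\fsig}{s}
\newcommand{\Fmult}[3]{\operatorname{m}_{#1}(#2 \leadsto #3)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
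\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title[Gieseker's problem for strongly F-regular singularities]{Recurrence of Frobenius summands and Gieseker's problem for strongly F-regular singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The indecomposable summands of the Frobenius pushforwards of a strongly F-regular local ring are the states of a positive recurrent Markov chain. We use this chain to control Frobenius \emph{pullbacks}. We show that every F-divided vector bundle on the regular locus of a complete strongly F-regular singularity comes from a representation of its finite \'etale fundamental group. This solves Gieseker's problem for these singularities, and it is the counterpart, for flat bundles in prime characteristic, of Braun's finiteness theorem for klt singularities.

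The main step is a gap theorem. The Frobenius pullbacks of a reflexive module either repeat, or move away from the free modules at the fastest possible order of growth, with a constant depending only on the ring. We deduce extension theorems for flat sheaves on strongly F-regular varieties.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In characteristic $p>0$, the role of a flat vector bundle is played by a bundle that descends along every power of the Frobenius endomorphism $F$. Over $\mathbb C$, a theorem of Malcev and Grothendieck says that a smooth projective variety without nontrivial finite \'etale covers has no nontrivial flat bundles. Gieseker \cite{Gie} conjectured the same in prime characteristic. The conjecture was proved by Esnault--Mehta \cite{EM} and extended to proper normal varieties by Langer--Zhang \cite{LZ}. Without properness much less is known. Esnault--Srinivas \cite{ES} treat smooth varieties over $\overline{\mathbb F}_p$ having a normal projective compactification with boundary of codimension at least two; see \cite{Kin,Bat} for other cases.

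The nonproper schemes that matter most in singularity theory are the regular loci of germs. Koll\'ar conjectured that the local fundamental group of a complex klt singularity is finite. Xu \cite{Xu} proved finiteness of its profinite completion. Greb--Kebekus--Peternell \cite{GKP} showed that flat bundles extend across klt singularities after a finite quasi-\'etale cover, and Braun \cite{Bra} proved the conjecture.

Strongly F-regular singularities are the prime characteristic analogues of klt singularities. For them, the analogue of Xu's theorem is due to Carvajal-Rojas--Schwede--Tucker \cite{CST}, and its global form is in \cite{BCGST}. Torsors under nonreduced finite group schemes are studied in \cite{CR,Via,QT}. All of these works concern finite covers. They leave open whether such a singularity can carry a flat bundle with infinite monodromy. In this article we show that it cannot.

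\begin{definition}
An \emph{F-divided bundle} on a scheme $U$ of characteristic $p$ is a sequence $E_\bullet=(E_n)_{n\geq 0}$ of vector bundles together with isomorphisms $\sigma_n\colon F^*E_{n+1}\to E_n$. Morphisms are sequences of bundle maps compatible with the $\sigma_n$. We denote the resulting category by $\Fdiv(U)$.
\end{definition}

On a smooth variety these are the coherent modules over the full ring of differential operators, also called stratified bundles \cite{Gie}. Let $k$ be an algebraically closed field of characteristic $p$. Let $R$ be a complete strongly F-regular local ring with residue field $k$, dimension $d\geq 2$ and F-signature $\fsig(R)$. An open set is \emph{big} if its complement has codimension at least two.

\begin{theoremx}[cf.\ Theorem~\ref{th: main}]\label{intro: main}
Let $U\subseteq \Spec R$ be a big open set, for example the regular locus. Then $\Fdiv(U)$ is equivalent to the category of finite-dimensional $k$-representations of the \'etale fundamental group $\pi_1(U)$. In particular:
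\begin{enumerate}
\item every F-divided bundle on $U$ has finite monodromy, of order prime to $p$ and at most $1/\fsig(R)$;
\item if $U$ is simply connected, every F-divided bundle on $U$ is trivial.
\end{enumerate}
\end{theoremx}

As in \cite{EM}, the task is to produce bundles isomorphic to one of their own Frobenius pullbacks. There, such bundles are found in a moduli space, after specializing to a finite field and applying a theorem of Hrushovski. We use none of these tools. Instead we take up the idea of Mukhopadhyay--Smirnov \cite{MS}. Once weighted by ranks, the multiplicities of the indecomposable summands of $F^e_*R$ form the distribution of a Markov chain at time $e$, and strong F-regularity makes this chain positive recurrent. In \cite{MS} the chain serves to prove convergence of multiplicities. We use it as a compactness principle: only finitely many states ever receive probability above a given threshold.

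To apply this principle, we attach to a reflexive $R$-module $M$ an integer $\nu(M)\geq 0$, which vanishes exactly when $M$ is free (Definition~\ref{de: order}). Write $M^{(e)}$ for the reflexive hull of $F^{e*}M$. Our key estimate, Theorem~\ref{th: key inequality}, shows that an indecomposable $M$ receives a definite probability at time $e$ as soon as $\nu(M^{(e)})/p^e$ is small. This leads to the following dichotomy.

\begin{theoremx}[cf.\ Theorem~\ref{th: gap}]\label{intro: gap}
There is a constant $\eta>0$, depending only on $R$, such that every finitely generated reflexive $R$-module $M$ satisfies exactly one of the following:
\begin{enumerate}
\item the sequence $(M^{(e)})_{e}$ is eventually periodic up to isomorphism;
\item $\nu(M^{(e)})\geq \eta\, p^e$ for every $e\geq 0$.
\end{enumerate}
\end{theoremx}

The modules in (1) are the modules of finite F-type of Dao--Se \cite{DS}. We point out three features of Theorem~\ref{intro: gap}.
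\begin{enumerate}
\item[(i)] The constant $\eta$ does not depend on $M$ or on its rank.
\item[(ii)] A small value of $\nu(M^{(e)})/p^e$ at a \emph{single} $e$ forces eventual periodicity. So the theorem applies to backward orbits of Frobenius pullback, such as F-divided bundles, as well as to forward orbits.
\item[(iii)] The order of growth in (2) is optimal; see Remark~\ref{re: optimal}.
\end{enumerate}

Next we pass to varieties. A \emph{cover} is a finite surjective morphism of normal varieties. It is \emph{quasi-\'etale} if it is \'etale over a big open set.

\begin{theoremx}[cf.\ Theorems~\ref{th: extension} and \ref{th: numerically flat}]\label{intro: global}
Let $X$ be a strongly F-regular variety over $k$.
\begin{enumerate}
\item An F-divided bundle on a big open subset of $X$ extends across the boundary after a generically \'etale cover. Zariski locally on $X$, a quasi-\'etale cover suffices.
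\item Let $X$ be projective, and let $\cE$ be a reflexive sheaf whose reflexive Frobenius pullbacks $\cE^{(e)}$ form a bounded family. Then $\cE$ is Cohen--Macaulay. For some $n$, the sheaf $\cE^{(n)}$ becomes locally free on covers of the two kinds in \textup{(1)}.
\end{enumerate}
\end{theoremx}

These are prime characteristic versions of the extension theorem and the flatness criterion of \cite{GKP}. They are weaker in one respect: our covers depend on the sheaf and are only locally quasi-\'etale. We also do not settle Gieseker's problem for arbitrary normal singularities, for which the equivalence in Theorem~\ref{intro: main} is false (Example~\ref{eg: elliptic}).

\subsection*{Organization of the material}
Section~\ref{se: Markov} recalls the facts about Markov chains that we need. Section~\ref{se: chain} sets up the chain of Frobenius summands and proves the key estimate. Theorems~\ref{intro: gap}, \ref{intro: main} and \ref{intro: global} are proved in Sections~\ref{se: gap}, \ref{se: Fdiv} and \ref{se: varieties}, respectively. Section~\ref{se: questions} lists what remains open.

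\section{Markov chains}\label{se: Markov}

Let $\cS$ be a countable set. An $\cS\times\cS$ matrix $P$ is \emph{stochastic} if its entries are nonnegative and each row sums to one. It is \emph{irreducible} if for all $x,y\in \cS$ there is an $e$ with $P^e(x,y)>0$. The following is the classical ergodic theorem; see \cite[Part~I, Sections~6--7]{Chu}.

\begin{theorem}\label{th: ergodic}
Let $P$ be an irreducible stochastic matrix, and suppose that $\liminf_e P^e(o,o)>0$ for some $o\in\cS$. Then $P$ is aperiodic and positive recurrent. Consequently there is a function $\pi\colon \cS\to(0,1]$ with $\sum_y\pi(y)=1$ such that $\lim_e P^e(x,y)=\pi(y)$ for all $x,y\in \cS$.
\end{theorem}

We use it only through the following consequence.

\begin{lemma}\label{le: tight}
In the setting of Theorem~\ref{th: ergodic}, for every $\delta>0$ the set
\[
\{y\in \cS \mid P^e(o,y)\geq\delta \text{ for some } e\geq 0\}
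\]
is finite.
\end{lemma}

\begin{proof}
Choose a finite set $B$ with $\sum_{y\in B}\pi(y)>1-\delta$. There is an $e_0$ such that $\sum_{y\in B}P^e(o,y)>1-\delta$ for all $e\geq e_0$. For such $e$, every $y\notin B$ has $P^e(o,y)<\delta$. Each $e<e_0$ contributes at most $1/\delta$ further states.
\end{proof}

\section{The chain of Frobenius summands}\label{se: chain}

\noindent\textbf{Notation and conventions.}
In Sections~\ref{se: chain}--\ref{se: Fdiv}, $(R,\m)$ is a complete strongly F-regular local ring of dimension $d\geq2$ with algebraically closed residue field $k$ of characteristic $p$. It is an F-finite Cohen--Macaulay normal domain. Modules are finitely generated, so the Krull--Remak--Schmidt theorem holds. We write $q=p^e$ and $M^\vee=\Hom_R(M,R)$. The $\m$-adic order of a nonzero element or ideal is denoted by $\ord$. As in \cite{MS}, $\Fmult{e}{M}{N}$ is the multiplicity of an indecomposable module $N$ in $F^e_*M$.

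\subsection{Frobenius basics}

The multiplicity of $R$ in a module $M$ is denoted by $\frk (M)$. It is the rank of the $k$-bilinear form induced by the pairing $M\times M^\vee\to R\to k$.

Put $a_e=\frk(F^e_*R)$. Every $a_e$ is positive because $R$ is F-split. The sequence $a_e/q^d$ converges to $\fsig(R)$ by \cite{Tuc}, and $\fsig(R)>0$ by \cite{AL}. Therefore
\[
\sigma\coloneqq\inf_{e\geq 0}\frac{a_e}{q^d}>0 .
\]

For a reflexive module $M$, set $M^{(e)}=(F^{e*}M)^{\vee\vee}$. A reflexive module is determined by its restriction to any big open set, and it is locally free on one. Hence $M\mapsto M^{(e)}$ preserves ranks and direct sums, and $(M^{(e)})^{(e')}\cong M^{(e+e')}$.

\begin{definition}[cf.\ {\cite[Section~4]{DS}}]
A reflexive module $M$ is \emph{periodic} if $M^{(n)}\cong M$ for some $n\geq1$. It has \emph{finite F-type} if the modules $M^{(e)}$ fall into finitely many isomorphism classes, or equivalently, if some $M^{(e)}$ is periodic.
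\end{definition}

Both properties are preserved by finite direct sums and by $M\mapsto M^{(1)}$.

\subsection{The order of a reflexive module}

\begin{definition}\label{de: order}
Let $M$ be reflexive of rank $r$. Let $\fd(M)$ be the ideal generated by the elements $\det(f\circ g)$, where $g\colon R^r\to M$ and $f\colon M\to R^r$ are linear maps. This ideal is nonzero, and we set $\nu(M)=\ord \fd(M)$.
\end{definition}

\begin{lemma}\label{le: order}
Let $M$ be a reflexive module.
\begin{enumerate}
\item $\nu(M)=0$ if and only if $M$ is free.
\item $\nu(M^\vee)=\nu(M)$.
\item If $N$ is a direct summand of $M$, then $\nu(N)\leq\nu(M)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If some $f\circ g$ is invertible, then $R^r$ is a summand of the torsion-free rank $r$ module $M$, so $M\cong R^r$. The converse is clear, and this proves (1). Part (2) follows by transposing $f$ and $g$.

For (3), write $M=N\oplus N'$ with $\rank N=n$. The ideal $\fd(M)$ is generated by the determinants $\det(\varphi_i(x_j))$ with $x_1,\dots,x_r\in M$ and $\varphi_1,\dots,\varphi_r\in M^\vee$. By multilinearity, we may take each $x_j$ in $N$ or in $N'$, and each $\varphi_i$ in $N^\vee$ or in $N'^\vee$. For rank reasons, such a determinant vanishes unless exactly $n$ of the $x_j$ lie in $N$ and exactly $n$ of the $\varphi_i$ lie in $N^\vee$. In that case the matrix is block diagonal after reordering. So $\fd(M)=\fd(N)\fd(N')\subseteq\fd(N)$.
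\end{proof}

We need Rees's form of Izumi's theorem \cite{Ree}; see also \cite{HS}. It states that if $v$ is a divisorial valuation centered at the maximal ideal of a complete local domain, then there is a constant $C_v$ with $v(c)\leq C_v\ord(c)$ for every nonzero element $c$ of the domain.

\begin{lemma}\label{le: length}
There is a constant $C>0$ such that, for all $0\neq c\in R$ and all $e\geq0$,
\[
\length\bigl(R/(cR+\m^{[q]})\bigr)\leq C\ord(c)\,q^{d-1}.
\]
\end{lemma}

\begin{proof}
We may assume $c\in\m$. Fix a Noether normalization $A=k[[x_1,\dots,x_d]]\subseteq R$. Since $R$ is Cohen--Macaulay, it is free over $A$, say of rank $n$. Let $g\in A$ be the determinant of multiplication by $c$. Then $g\neq 0$, and $g\in cR$ by the Cayley--Hamilton theorem. Let $t$ be the order of $g$ in $A$.

After a linear change of the variables, $g(x_1,0,\dots,0)$ has order $t$. Then $A/gA$ is free of rank $t$ over $k[[x_2,\dots,x_d]]$. Therefore
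\[
\length\bigl(R/(cR+\m^{[q]})\bigr)\leq \length\bigl(R/(g,x_2^q,\dots,x_d^q)R\bigr)=n\,t\,q^{d-1}.
\]

It remains to bound $t$. Let $V$ be the valuation ring of the order valuation of $A$, and let $V'$ be its integral closure in the fraction field of $R$. As $V$ is excellent, $V'$ is finite over $V$. Hence
\[
t=\length_V(V'/cV')=\sum_i f_i\,v_i(c),
\]
where the $v_i$ are the normalized valuations at the finitely many maximal ideals of $V'$, and the $f_i$ are the residue degrees. Each $v_i$ is a divisorial valuation of $R$ centered at $\m$. So $C=n\sum_if_iC_{v_i}$ works.
\end{proof}

We keep this constant $C$ from now on. The next estimate is the usual comparison from the theory of F-signature (cf.\ \cite[Section~4]{Tuc}). What we need is the explicit dependence of its error term on the module.

\begin{proposition}\label{pr: free summands}
For every reflexive module $M$ of rank $r$ and every $e\geq 0$,
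\[
\frk(F^e_*M)\geq r\bigl(a_e-C\,\nu(M)\,q^{d-1}\bigr).
\]
\end{proposition}

\begin{proof}
Choose $f$ and $g$ as in Definition~\ref{de: order} such that $c=\det(f\circ g)$ has order $\nu(M)$. The cokernel of $f$ is a quotient of $(R/cR)^r$. Let $\rho\colon F^e_*R^r\to R^{ra_e}$ be a surjection, and put $h=\rho\circ F^e_*f$.

The cokernel of $h$ is a quotient of $F^e_*(R/cR)^r$. Since $k$ is perfect, the latter is generated by $r\length(R/(cR+\m^{[q]}))$ elements. By Lemma~\ref{le: length}, the rank $b$ of $h\otimes k$ is therefore at least $ra_e-rC\nu(M)q^{d-1}$. Composing $h$ with the projection to $b$ suitable coordinates gives, by Nakayama's lemma, a surjection $F^e_*M\to R^b$. This surjection splits.
\end{proof}

\subsection{The transition matrix}

Let $\cS$ be the countable set of isomorphism classes of indecomposable summands of the modules $F^e_*R$, $e\geq 0$. Its members are maximal Cohen--Macaulay. Following \cite{MS}, define for $X,Y\in\cS$
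\[
P(X,Y)=\frac{\Fmult{1}{X}{Y}\,\rank Y}{p^d\rank X}.
\]
Since $\rank F_*X=p^d\rank X$, the matrix $P$ is stochastic. By the Krull--Remak--Schmidt theorem,
\[
P^e(X,Y)=\frac{\Fmult{e}{X}{Y}\,\rank Y}{q^d\rank X}.
\]
We set $P^e(R,Y)=0$ for an indecomposable module $Y\notin \cS$.

The next statement also follows from the total rank formula for strongly F-regular rings proved in \cite{MS}. We include the short argument.

\begin{proposition}\label{pr: tight}
For every $\delta>0$, only finitely many indecomposable modules $X$, up to isomorphism, satisfy $P^e(R,X)\geq\delta$ for some $e\geq0$.
\end{proposition}

\begin{proof}
Every state can be reached from $R$ by the definition of $\cS$. Conversely, for $X\in \cS$, Proposition~\ref{pr: free summands} gives $P^e(X,R)\geq\sigma-C\nu(X)/q$, which is positive for large $e$. So $P$ is irreducible. Moreover $P^e(R,R)=a_e/q^d\geq\sigma$ for all $e$. Now apply Lemma~\ref{le: tight}.
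\end{proof}

\subsection{Multiplicities and Frobenius pullbacks}

The following lemma adapts an argument of Benson--Carlson \cite{BC} from modular representation theory.

\begin{lemma}\label{le: trace}
Let $X$ and $Y$ be reflexive modules, with $X$ indecomposable. Then $\frk\Hom_R(X,Y)$ is at most the multiplicity of $X$ in $Y$.
\end{lemma}

\begin{proof}
Both numbers are additive in $Y$, so we may assume that $Y$ is indecomposable. The generic trace of an endomorphism of $X$ lies in $R$, because $R$ is normal and $X$ is free at the primes of height one. The pairing $(f,g)\mapsto\tr(g\circ f)$ gives a map
\[
\Hom_R(Y,X)\longrightarrow\Hom_R(X,Y)^\vee .
\]
This map between reflexive modules is an isomorphism in codimension one, hence an isomorphism. So $\frk\Hom_R(X,Y)$ is the rank of the trace pairing modulo $\m$.

The ring $\End_R(X)$ is local. Let $J$ be its radical. Since $k$ is algebraically closed, $\End_R(X)/J=k$. If $\theta\in J$, then $\theta^{p^j}\in\m\End_R(X)$ for large $j$. Therefore
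\[
\tr(\theta)^{p^j}=\tr(\theta^{p^j})\in\m,
\]
and so $\tr(J)\subseteq\m$.

If $Y\not\cong X$, every composition $X\to Y\to X$ lies in $J$, and the pairing vanishes modulo $\m$. If $Y=X$, the pairing modulo $\m$ factors through $\End_R(X)/J$ in each variable, so it has rank at most one.
\end{proof}

\begin{theorem}\label{th: key inequality}
For every indecomposable reflexive module $X$ and every $e\geq0$,
\[
P^e(R,X)\ \geq\ (\rank X)^2\left(\frac{a_e}{q^d}-C\,\frac{\nu(X^{(e)})}{q}\right).
\]
\end{theorem}

\begin{proof}
By adjunction,
\[
\Hom_R(X,F^e_*R)\cong F^e_*\Hom_R(F^{e*}X,R)\cong F^e_*\bigl((X^{(e)})^\vee\bigr).
\]
Lemma~\ref{le: trace}, Proposition~\ref{pr: free summands} and Lemma~\ref{le: order}(2) now give
\[
\Fmult{e}{R}{X}\geq\frk F^e_*\bigl((X^{(e)})^\vee\bigr)\geq \rank (X)\bigl(a_e-C\nu(X^{(e)})q^{d-1}\bigr).
\]
Multiply both sides by $\rank(X)/q^d$.
\end{proof}

\begin{remark}
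For a tame quotient singularity with group $G$ acting without pseudo-reflections, and an indecomposable module of covariants $X$, both sides converge to $(\rank X)^2/|G|$ by \cite{HN}. So the estimate is asymptotically sharp.
\end{remark}

\section{The gap theorem}\label{se: gap}

Polstra \cite{Pol} proved that the torsion of the class group of $R$ is finite by placing all torsion classes inside one module $F^e_*R$. The next theorem is in the same spirit, but it allows arbitrary ranks and lets $e$ vary with the module. The recurrence of the chain is what makes this possible.

\begin{theorem}\label{th: finiteness}
Put $\varepsilon=\sigma/(2C)$. There is a finite set $\Sigma\subseteq\cS$ with the following property. If $M$ is reflexive and $\nu(M^{(e)})\leq\varepsilon p^e$ for some $e\geq0$, then every indecomposable summand of $M$ belongs to $\Sigma$.
\end{theorem}

\begin{proof}
Let $\Sigma$ be the set of $X\in\cS$ such that $P^e(R,X)\geq\sigma/2$ for some $e$. It is finite by Proposition~\ref{pr: tight}.

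Let $X$ be an indecomposable summand of a module $M$ as in the statement. Then $X^{(e)}$ is a summand of $M^{(e)}$, so $\nu(X^{(e)})\leq\varepsilon p^e$ by Lemma~\ref{le: order}(3). Theorem~\ref{th: key inequality} gives $P^e(R,X)\geq\sigma-C\varepsilon=\sigma/2$. In particular $X\in\cS$, and $X\in\Sigma$.
\end{proof}

\begin{theorem}\label{th: gap}
There are $\eta>0$ and $n_0\geq0$, depending only on $R$, such that the following are equivalent for a reflexive module $M$:
\begin{enumerate}
\item $\nu(M^{(e)})<\eta p^e$ for some $e\geq0$;
\item $M$ has finite F-type;
\item $M^{(n_0)}$ is periodic.
\end{enumerate}
When they hold, $M$ is a direct sum of members of $\Sigma$. In particular, $M$ is maximal Cohen--Macaulay.
\end{theorem}

That modules of finite F-type are Cohen--Macaulay was first shown in \cite[Corollary~3.12]{DS}.

\begin{proof}
For $X\in\Sigma$ put $\gamma(X)=\inf_{e\geq0}\nu(X^{(e)})/p^e$. We claim that $X$ has finite F-type if $\gamma(X)=0$.

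If $\nu(X^{(e)})=0$ for some $e$, then $X^{(e)}$ is free and the claim holds. Otherwise there is a sequence $e_i\to\infty$ with $\nu(X^{(e_i)})/p^{e_i}\to0$. Fix $n\geq0$. For large $i$,
\[
\nu\bigl((X^{(n)})^{(e_i-n)}\bigr)=\nu(X^{(e_i)})\leq\varepsilon\, p^{e_i-n}.
\]
By Theorem~\ref{th: finiteness}, $X^{(n)}$ is a direct sum of members of $\Sigma$. Only finitely many such sums have rank equal to $\rank X$. This proves the claim.

Let $\eta$ be the minimum of $\varepsilon$ and the nonzero numbers $\gamma(X)$, $X\in\Sigma$. Choose $n_0$ so that $X^{(n_0)}$ is periodic for every $X\in\Sigma$ with $\gamma(X)=0$. Both choices are possible because $\Sigma$ is finite.

Assume (1), and let $X$ be an indecomposable summand of $M$. Then $X\in\Sigma$ by Theorem~\ref{th: finiteness}. By Lemma~\ref{le: order}(3), $\gamma(X)<\eta$, so $\gamma(X)=0$. Thus $M^{(n_0)}$ is a direct sum of periodic modules. This gives (3) and the last assertion.

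Clearly (3) implies (2). If (2) holds, then $\nu(M^{(e)})$ is bounded, which implies (1).
\end{proof}

\begin{remark}\label{re: optimal}
Let $c=\det(f\circ g)\neq0$ be as in Definition~\ref{de: order}. Pulling back $f$ and $g$ shows that $c^q\in\fd(M^{(e)})$. For any divisorial valuation $v$ centered at $\m$, we get $\nu(M^{(e)})\leq v(c)\,q$. So the sequence $\nu(M^{(e)})$ is either bounded or of exact order $p^e$.
\end{remark}

Applied to backward orbits, the theorem says that a module admitting a sufficiently high Frobenius root is periodic.

\begin{corollary}\label{cor: roots}
Let $M$ and $N$ be reflexive modules with $M\cong N^{(e)}$. If $e\geq n_0$ and $p^e>\nu(M)/\eta$, then $M$ is periodic.
\end{corollary}

\begin{proof}
We have $\nu(N^{(e)})<\eta p^e$, so $N^{(n_0)}$ is periodic by Theorem~\ref{th: gap}. Hence so is $M\cong (N^{(n_0)})^{(e-n_0)}$.
\end{proof}

\section{F-divided bundles on a germ}\label{se: Fdiv}

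We use the following two theorems.

\begin{theorem}[{\cite[Theorem~A]{CST}}]\label{th: CST}
For every big open set $U\subseteq\Spec R$, the \'etale fundamental group $\pi_1(U)$ is finite. Its order is prime to $p$ and at most $1/\fsig(R)$.
\end{theorem}

\begin{theorem}[{\cite[Proposition~4.1.1]{Kat}, \cite[Satz~1.4]{LS}}]\label{th: LS}
Let $E$ be a vector bundle on a connected normal noetherian $k$-scheme $U$. If $F^{n*}E\cong E$ for some $n\geq1$, then $E$ becomes trivial on a connected finite \'etale cover of $U$.
\end{theorem}

Let $\one$ denote the F-divided bundle whose terms are all $\cO$, with the canonical isomorphisms. An F-divided bundle is \emph{trivial} if it is isomorphic to $\one^{\oplus r}$ for some $r$. The next lemma is standard.

\begin{lemma}\label{le: complete}
Let $(S,\n)$ be a complete noetherian local ring of characteristic $p$ with residue field $k$. Then every F-divided bundle on $\Spec S$ is trivial, and $\End(\one)=k$.
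\end{lemma}

\begin{proof}
Let $(N_n,\sigma_n)$ be F-divided of rank $r$. Define $\phi\colon N_{n+1}\to N_n$ by $\phi(y)=\sigma_n(1\otimes y)$. This map is additive and satisfies $\phi(ty)=t^p\phi(y)$ for $t\in S$. Since $k$ is perfect, it induces bijections $N_{n+1}/\n N_{n+1}\to N_n/\n N_n$ that take bases to bases.

We can thus choose bases $b_n$ of $N_n$ with $\phi(b_{n+1})\equiv b_n$ modulo $\n$. Then
\[
\phi^{j+1}(b_{n+j+1})\equiv\phi^j(b_{n+j})\pmod{\n^{p^j}N_n}.
\]
So $b_n'=\lim_j\phi^j(b_{n+j})$ exists. It is a basis of $N_n$, and $\phi(b'_{n+1})=b'_n$. These bases give an isomorphism with $\one^{\oplus r}$.

An endomorphism of $\one$ is a sequence $(t_n)$ in $S$ with $t_{n+1}^p=t_n$. Write $t_n=\lambda_n+u_n$, with $\lambda_n$ in the coefficient field $k$ and $u_n\in\n$. Then $u_n=u_{n+j}^{p^j}$ for all $j$, so $u_n=0$.
\end{proof}

\subsection{Finiteness of monodromy}

Fix a big open set $U\subseteq\Spec R$. Let $\tau\colon V\to U$ be its universal \'etale cover, with finite Galois group $G=\pi_1(U)$. Let $(S,\n)$ be the normalization of $R$ in the function field of $V$. It is a complete normal local domain with residue field $k$, and $V$ is a big open subset of $\Spec S$. In particular $\Gamma(V,\cO_V)=S$.

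By Lemma~\ref{le: complete}, the trivial objects of $\Fdiv(V)$ form a full subcategory equivalent to finite-dimensional $k$-vector spaces. By Galois descent, $\Fdiv(U)$ is the category of $G$-equivariant objects of $\Fdiv(V)$. We obtain a fully faithful functor
\[
\Rep_k(G)\longrightarrow\Fdiv(U),
\]
which sends $W$ to the descent of $W\otimes_k\one$. Its essential image consists of the objects that become trivial on $V$.

\begin{theorem}\label{th: main}
The functor $\Rep_k(G)\to\Fdiv(U)$ is an equivalence. Moreover, let $E_\bullet$ correspond to the representation $W$, and put $M_n=\Gamma(U,E_n)$. Then:
\begin{enumerate}
\item every $M_n$ is a periodic maximal Cohen--Macaulay module;
\item if $M_0$ is free, then $G$ acts trivially on $W$, and all the $M_n$ are free.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $E_\bullet$ be any object of $\Fdiv(U)$, of rank $r$, and put $M_n=\Gamma(U,E_n)$. These are finitely generated reflexive modules, and $M_n\cong M_{n+e}^{(e)}$ for every $e$. Taking $e$ large in Corollary~\ref{cor: roots} shows that $M_n$ is periodic. It is maximal Cohen--Macaulay by Theorem~\ref{th: gap}. This proves (1).

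Restricting to $U$, we find that $E_n$ is isomorphic to one of its own Frobenius pullbacks. By Theorem~\ref{th: LS}, it becomes trivial on a connected finite \'etale cover of $U$, hence on $V$. So each $N_n=\Gamma(V,\tau^*E_n)$ is a free $S$-module. Since $V$ is big in $\Spec S$, the maps $\sigma_n$ extend to isomorphisms $F^*N_{n+1}\to N_n$. By Lemma~\ref{le: complete}, $\tau^*E_\bullet$ is trivial. This proves the equivalence.

For (2), we have $N_0\cong W\otimes_kS$ compatibly with the action of $G$. If $M_0$ is free, then also $N_0\cong S^r$ compatibly with $G$, where $G$ acts on $S^r$ coordinatewise. The group acts trivially on $S/\n=k$. Reducing modulo $\n$ shows that it acts trivially on $W$. Then $E_\bullet$ is trivial.
\end{proof}

Together with Theorem~\ref{th: CST}, this proves Theorem~\ref{intro: main}.

\subsection{Examples}

Neither strong F-regularity nor completeness can be dropped from Theorem~\ref{th: main}.

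\begin{example}\label{eg: elliptic}
Let $B$ be the completed section ring of an ample line bundle on an ordinary elliptic curve $Z$. This ring is normal and F-split, and $\Pic^0(Z)$ embeds in its class group.

Choose $L_n\in\Pic^0(Z)$ of exact order $p^n$ with $L_{n+1}^{\otimes p}\cong L_n$. The pullbacks of the $L_n$ form an F-divided line bundle on the punctured spectrum of $B$. Its terms have unbounded order. So it does not come from a character of a finite group, and it has infinite monodromy.
\end{example}

\begin{example}
Let $A$ be the henselization of $k[x,y]$ at the origin. Its spectrum is simply connected. For $\alpha=\sum_n\alpha_np^n\in\mathbb Z_p$ with $0\leq\alpha_n<p$, take $E_n=\cO$ and let $\sigma_n$ be multiplication by $(1+x)^{\alpha_n}$.

A trivialization of $E_\bullet$ would force the series $(1+x)^\alpha\in\mathbb F_p[[x]]$ to lie in $A$, and hence to be algebraic over $\mathbb F_p(x)$. This happens for only countably many $\alpha$.
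\end{example}

\section{Strongly F-regular varieties}\label{se: varieties}

In this section $X$ is a strongly F-regular variety over $k$ of dimension $d\geq2$. For a closed point $x$, the completion $\widehat\cO_{X,x}$ is strongly F-regular, so the previous sections apply to it. For a reflexive sheaf $\cM$, put $\cM^{(e)}=(F^{e*}\cM)^{\vee\vee}$. This operation commutes with localization and completion.

\begin{lemma}\label{le: Zariski}
Let $\cM$ be a reflexive sheaf on $X$ which is locally free on a big open set $U$. Suppose that $\widehat\cM_x$ is periodic at a closed point $x$. Then there is an open neighborhood $X'$ of $x$ such that:
\begin{enumerate}
\item $\cM^{(n)}|_{X'}\cong\cM|_{X'}$ for some $n\geq 1$;
\item there is a cover $Y'\to X'$, \'etale over $U\cap X'$, such that the pullback of $\cM$ is trivial over the preimage of $U\cap X'$.
\end{enumerate}
\end{lemma}

\begin{proof}
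Finitely generated modules over a noetherian local ring with isomorphic completions are isomorphic \cite[Corollary~1.15]{LW}. So $\cM^{(n)}_x\cong\cM_x$ for some $n\geq1$, and this isomorphism extends to a neighborhood $X'$. For (2), apply Theorem~\ref{th: LS} on $U\cap X'$, and normalize $X'$ in the resulting cover.
\end{proof}

Suppose that $X$ is the union of finitely many such open sets $X'_i$, with covers $Y_i'$. Let $Y$ be the normalization of $X$ in a compositum of the function fields of the $Y_i'$. Then $Y\to X$ is a generically \'etale cover, and over $X_i'$ it factors through $Y_i'$. We call $Y$ a \emph{common cover} of the $Y_i'$.

\subsection{Extension of F-divided bundles}

\begin{theorem}\label{th: extension}
Let $j\colon U\to X$ be the inclusion of a big open set, and let $E_\bullet\in\Fdiv(U)$.
\begin{enumerate}
\item The sheaves $j_*E_n$ are Cohen--Macaulay. The object $E_\bullet$ extends to an F-divided bundle on $X$ if and only if $j_*E_0$ is locally free.
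\item Every closed point of $X$ has an open neighborhood with a quasi-\'etale cover to which the pullback of $E_\bullet$ extends as an F-divided bundle.
\item There is a generically \'etale cover $Y\to X$ to which the pullback of $E_\bullet$ extends as an F-divided bundle.
\item Suppose that, for every closed point $x$, each finite \'etale cover of $U\cap\Spec\cO_{X,x}$ extends to a finite \'etale cover of $\Spec\cO_{X,x}$. Then restriction $\Fdiv(X)\to\Fdiv(U)$ is an equivalence.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $x$ be a closed point, and let $\widehat U_x$ be the preimage of $U$ in $\Spec\widehat\cO_{X,x}$. It is a big open set. By flat base change, the completion of $j_*E_n$ at $x$ is $\Gamma(\widehat U_x,E_n)$.

By Theorem~\ref{th: main}, these completions are Cohen--Macaulay, and they are all free if the one with $n=0$ is free. If all the $j_*E_n$ are locally free, the isomorphisms $\sigma_n$ extend to $X$ because $U$ is big. Conversely, the terms of any extension must be the sheaves $j_*E_n$. This proves (1).

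By Theorem~\ref{th: main}(1), Lemma~\ref{le: Zariski} applies to $j_*E_0$ at $x$. Let $Y'\to X'$ be the resulting cover. A quasi-\'etale cover of a strongly F-regular variety is strongly F-regular \cite[Theorem~2.7]{Wat}. The pullback of $E_0$ is trivial on a big open subset of $Y'$. So (1), applied to $Y'$, proves (2).

For (3), choose finitely many such $X_i'$ covering $X$, and let $Y$ be a common cover of the $Y_i'$. The extensions on the $Y_i'$ pull back to extensions over the preimages of the $X'_i$. These agree on the preimage of $U$, which is big in the normal variety $Y$. So they glue.

Under the hypothesis of (4), the cover $Y'\to X'$ is \'etale over $\Spec\cO_{X,x}$. There the pullback of $j_*E_0$ is reflexive and trivial on a big open set, hence free. By faithful flatness, $j_*E_0$ is free at $x$. So every object extends by (1). Restriction is fully faithful because $U$ is big.
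\end{proof}

\begin{remark}
If $\fsig(\cO_{X,x})>1/2$ for every closed point $x$, then each $\widehat U_x$ is simply connected by Theorem~\ref{th: CST}. In this case every F-divided bundle on $U$ extends to $X$, by Theorems~\ref{th: main} and \ref{th: extension}(1).
\end{remark}

\subsection{Sheaves with slowly growing Frobenius pullbacks}

\begin{theorem}\label{th: numerically flat}
Suppose that $X$ is projective, with a very ample line bundle $\cO(1)$, and let $\cE$ be a reflexive sheaf. Suppose that there are integers $m_e\geq1$ with $\liminf_e m_e/p^e=0$ such that $\cE^{(e)}(m_e)$ and $(\cE^{(e)})^\vee(m_e)$ are generated by global sections at the generic point.

Then $\cE$ is Cohen--Macaulay. Moreover, there is an $n$ such that the reflexive pullback of $\cE^{(n)}$ is locally free on a quasi-\'etale cover of a neighborhood of any given closed point, and also on a generically \'etale cover of $X$.
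\end{theorem}

If the sheaves $\cE^{(e)}$ form a bounded family, then so do their duals, and $m_e$ can be taken constant. So this theorem contains Theorem~\ref{intro: global}(2).

\begin{proof}
Let $r=\rank\cE$. By hypothesis, there are maps
\[
\cO(-m_e)^{r}\xrightarrow{\ g\ }\cE^{(e)}\xrightarrow{\ f\ }\cO(m_e)^{r}
\]
which are isomorphisms at the generic point. So $\det(f\circ g)$ is a nonzero section of $\cO(2rm_e)$.

Fix a closed point $x$. The order of this section at $x$ is at most the multiplicity of its divisor at $x$. That multiplicity is at most the degree of the divisor. Hence
\[
\nu\bigl(\widehat\cE_x^{\,(e)}\bigr)\leq 2r\,m_e\deg X .
\]
For suitable $e$, the right side is less than $\eta p^e$, where $\eta$ is the constant of Theorem~\ref{th: gap} for $\widehat\cO_{X,x}$. Therefore $\widehat\cE_x$ is Cohen--Macaulay, and $\widehat\cE_x^{\,(n_x)}$ is periodic for some $n_x$.

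Apply Lemma~\ref{le: Zariski} to $\cE^{(n_x)}$. Choose finitely many of the resulting neighborhoods that cover $X$, and let $n$ be the largest of the corresponding $n_x$. Frobenius pullbacks of trivial bundles are trivial. So the reflexive pullback of $\cE^{(n)}$ is trivial on each of the corresponding covers $Y_i'$, and it is locally free on a common cover.
\end{proof}

\section{Questions}\label{se: questions}

Example~\ref{eg: elliptic} shows that finiteness of monodromy fails outside the strongly F-regular setting. It does not rule out the weaker statement in Theorem~\ref{intro: main}(2).

\begin{question}
Let $B$ be a complete normal local domain with residue field $k$ whose regular locus is simply connected. Is every F-divided bundle on the regular locus trivial?
\end{question}

Our method does not apply to this question, since it relies on the positivity of the F-signature.

Theorem~\ref{th: extension}(4) assumes that covers extend at every local ring. The theorem of \cite{GKP} makes this assumption only for covers of the whole regular locus.

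\begin{question}
Let $X$ be a strongly F-regular quasi-projective variety such that $\pi_1(X_{\mathrm{reg}})\to\pi_1(X)$ is an isomorphism. Does every F-divided bundle on $X_{\mathrm{reg}}$ extend to $X$?
\end{question}

By \cite{BCGST}, a positive answer would give a single quasi-\'etale cover that works for all F-divided bundles. Finally, Braun's theorem holds for klt pairs, which suggests the following.

\begin{question}
Let $(R,\Delta)$ be a strongly F-regular pair with $\Delta=\sum_i(1-1/m_i)D_i$, where $p\nmid m_i$ for all $i$. Does Theorem~\ref{intro: main} hold on the regular locus of the associated root stack?
\end{question}

\begin{thebibliography}{BCGST}

\bibitem[AL]{AL} I.~Aberbach and G.~Leuschke, \emph{The F-signature and strong F-regularity}, Math. Res. Lett. 10 (2003), 51--56.

\bibitem[Bat]{Bat} G.~Battiston, \emph{Gieseker conjecture for homogeneous spaces}, arXiv:1612.02154.

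\bibitem[BC]{BC} D.~Benson and J.~Carlson, \emph{Nilpotent elements in the Green ring}, J. Algebra 104 (1986), 329--350.

\bibitem[BCGST]{BCGST} B.~Bhatt, J.~Carvajal-Rojas, P.~Graf, K.~Schwede and K.~Tucker, \emph{\'Etale fundamental groups of strongly F-regular schemes}, Int. Math. Res. Not. (2019), 4325--4339.

\bibitem[Bra]{Bra} L.~Braun, \emph{The local fundamental group of a Kawamata log terminal singularity is finite}, Invent. Math. 226 (2021), 845--896.

\bibitem[CR]{CR} J.~Carvajal-Rojas, \emph{Finite torsors over strongly F-regular singularities}, \'Epijournal G\'eom. Alg\'ebrique 6 (2022), Art.~1.

\bibitem[CST]{CST} J.~Carvajal-Rojas, K.~Schwede and K.~Tucker, \emph{Fundamental groups of F-regular singularities via F-signature}, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018), 993--1016.

\bibitem[Chu]{Chu} K.~L.~Chung, \emph{Markov chains with stationary transition probabilities}, 2nd ed., Springer, 1967.

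\bibitem[DS]{DS} H.~Dao and T.~Se, \emph{Finite F-type and F-abundant modules}, arXiv:1603.00334.

\bibitem[EM]{EM} H.~Esnault and V.~Mehta, \emph{Simply connected projective manifolds in characteristic $p>0$ have no nontrivial stratified bundles}, Invent. Math. 181 (2010), 449--465.

\bibitem[ES]{ES} H.~Esnault and V.~Srinivas, \emph{Simply connected varieties in characteristic $p>0$}, Compos. Math. 152 (2016), 255--287.

\bibitem[Gie]{Gie} D.~Gieseker, \emph{Flat vector bundles and the fundamental group in non-zero characteristics}, Ann. Scuola Norm. Sup. Pisa 2 (1975), 1--31.

\bibitem[GKP]{GKP} D.~Greb, S.~Kebekus and T.~Peternell, \emph{\'Etale fundamental groups of Kawamata log terminal spaces, flat sheaves, and quotients of abelian varieties}, Duke Math. J. 165 (2016), 1965--2004.

\bibitem[HN]{HN} M.~Hashimoto and Y.~Nakajima, \emph{Generalized F-signature of invariant subrings}, J. Algebra 443 (2015), 142--152.

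\bibitem[HS]{HS} R.~H\"ubl and I.~Swanson, \emph{Discrete valuations centered on local domains}, J. Pure Appl. Algebra 161 (2001), 145--166.

\bibitem[Kat]{Kat} N.~Katz, \emph{$p$-adic properties of modular schemes and modular forms}, Lecture Notes in Math. 350, Springer, 1973, 69--190.

\bibitem[Kin]{Kin} L.~Kindler, \emph{Evidence for a generalization of Gieseker's conjecture on stratified bundles in positive characteristic}, arXiv:1210.7634.

\bibitem[LS]{LS} H.~Lange and U.~Stuhler, \emph{Vektorb\"undel auf Kurven und Darstellungen der algebraischen Fundamentalgruppe}, Math. Z. 156 (1977), 73--83.

\bibitem[LZ]{LZ} A.~Langer and L.~Zhang, \emph{F-divided bundles on normal F-finite schemes}, arXiv:2510.10582.

\bibitem[LW]{LW} G.~Leuschke and R.~Wiegand, \emph{Cohen--Macaulay representations}, Amer. Math. Soc., 2012.

\bibitem[MS]{MS} A.~Mukhopadhyay and I.~Smirnov, \emph{A dynamical approach to Frobenius splitting}, arXiv preprint, October 2026.

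\bibitem[Pol]{Pol} T.~Polstra, \emph{A theorem about maximal Cohen--Macaulay modules}, arXiv:2002.04661.

\bibitem[QT]{QT} \emph{Quasi-torsor covers of local splinters are tame}, arXiv:2612.13485.

\bibitem[Ree]{Ree} D.~Rees, \emph{Izumi's theorem}, in Commutative algebra (Berkeley, 1987), Springer, 1989, 407--416.

\bibitem[Tuc]{Tuc} K.~Tucker, \emph{F-signature exists}, Invent. Math. 190 (2012), 743--765.

\bibitem[Via]{Via} C.~Vial, \emph{Fundamental group schemes of globally F-regular varieties}, arXiv:2607.26785.

\bibitem[Wat]{Wat} K.-i.~Watanabe, \emph{F-regular and F-pure normal graded rings}, J. Pure Appl. Algebra 71 (1991), 341--350.

\bibitem[Xu]{Xu} C.~Xu, \emph{Finiteness of algebraic fundamental groups}, Compos. Math. 150 (2014), 409--414.

\end{thebibliography}

\end{document}
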